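\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\title{Factors, joinings and quasi-similarity\\ of deterministic Gaussian automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find all factors of every mixing Gaussian automorphism of zero entropy. Each is the algebra of invariants of a compact group of orthogonal operators, and every isomorphism between two such factors is linear. Mild mixing suffices for this, and weak mixing does not. Pairwise independent self-joinings of these automorphisms are products. The ergodic self-joinings of an ergodic Gaussian automorphism are all Gaussian if and only if its spectral type is singular to all its non-trivial translates. A mixing subgaussian process with singular spectral measure is Gaussian. Applications are given to quasi-similarity and to a question of Ryzhikov and Thouvenot on hereditarily stable properties.
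\end{abstract}

\section{Introduction}

A factor of a measure-preserving automorphism is an invariant $\sigma$-algebra. A joining of two automorphisms is an invariant coupling, or equivalently a Markov operator intertwining them. Vershik \cite{V} proposed to compare systems by means of such operators. Following \cite{RT}, we call two systems quasi-similar if some Markov intertwiner is injective and has dense range. Ryzhikov and Thouvenot \cite{RT} proved that all Bernoulli shifts are quasi-similar, whatever their entropies. They then turned to deterministic systems, that is, systems of zero entropy, and pointed to Gaussian and Poisson automorphisms as a source of examples.

Gaussian automorphisms occur on both sides of this division. An absolutely continuous spectral measure gives a Bernoulli shift, and a singular one gives a deterministic system \cite{R}. A Gaussian automorphism always has factors of linear origin: one takes an invariant subspace of the Gaussian space and keeps the sets fixed by a compact group of its orthogonal operators. The even factor of Newton and Parry \cite{NP} is the simplest example. The factor problem asks whether a deterministic Gaussian automorphism has any others.

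Thouvenot \cite{Th} answered this for spectral measures on Kronecker sets, using the Foia\c s--Str\u atil\u a theorem \cite{FS}. Lema\'nczyk, Parreau and Thouvenot \cite{LPT} answered it for the GAG automorphisms, those whose ergodic self-joinings are all Gaussian. This class contains the Gaussian automorphisms with simple spectrum. Factors generated by functions of finitely many coordinates were treated in \cite{ILRS}. We know of no earlier description of all factors outside the GAG class.

We solve the factor problem for every mildly mixing deterministic Gaussian automorphism, in particular for every mixing one, and we find all isomorphisms between the factors (Theorem \ref{main}). Nothing is assumed about the multiplicity or the convolution powers of the spectral measure, so the spectrum may have a Lebesgue component. An example shows that the theorem fails under weak mixing alone.

We also characterize the GAG class: the spectral type must be singular to its non-trivial translates, and this is enough (Theorem \ref{gag}). Del Junco and Rudolph \cite{JR} asked whether pairwise independent self-joinings of a weakly mixing deterministic system must be products. Host \cite{H} proved this when the whole spectrum is singular. We prove it for all mildly mixing deterministic Gaussian automorphisms. Finally, Markov images of their Gaussian spaces in mildly mixing systems remain Gaussian (Theorem \ref{image}). This gives a theorem of Foia\c s--Str\u atil\u a type for subgaussian processes, with no arithmetic condition on the singular spectral measure.

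These results come from one identity, valid in every joining (Theorem \ref{key}). Its proof reveals a process gradually through Gaussian noise, as in Eldan's stochastic localization \cite{E}. The conditional covariances are analysed by a spectral argument that goes back to Host \cite{H}. The frequencies are revealed in order of the information they carry.

\section{Factors of Gaussian automorphisms}

Let $U$ be an orthogonal operator with continuous spectrum on a real separable Hilbert space $H$. Let $X(h)$, $h\in H$, be centered jointly Gaussian variables that generate the $\sigma$-algebra, with $\E X(h)X(g)=\langle h,g\rangle$. The Gaussian automorphism $T_U$ is defined by $X(h)\circ T_U=X(Uh)$. For a closed subspace $L\subset H$, let $\cB(L)$ be the $\sigma$-algebra generated by $X(h)$, $h\in L$.

We identify real $L^2$ with $\bigoplus_{n\ge0}H^{\odot n}$ and write $f=\sum f_n$. A contraction $A:H\to H'$ defines $\Gamma(A)=\bigoplus A^{\odot n}$. This is the Markov operator of the Gaussian coupling in which $\E X(h)X'(g)=\langle Ah,g\rangle$.

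For $n\ge1$ regard $f_n$ as a Hilbert--Schmidt operator $M_n:H^{\otimes(n-1)}\to H$. Given a factor $\cY$, let $H_\cY$ be the closed span of the ranges of all $M_n$ with $f\in L^2(\cY)$. It is the smallest closed subspace $L$ with $\cY\subset\cB(L)$, and it is $U$-invariant. Let $K_\cY$ be the group of orthogonal operators $k$ of $H_\cY$ such that $\Gamma(k)$ is the identity on $L^2(\cY)$. It is strongly closed and normalized by $U$.

A function $f$ is \emph{rigid} if $f\circ T^{n_j}\to f$ for some $n_j\to\infty$. An automorphism is \emph{mildly mixing} if all its rigid functions are constant.

\begin{theorem}\label{main}
Let $T_U$ and $T_{U'}$ be deterministic and mildly mixing.

\textup{(a)} For every factor $\cY$ of $T_U$ the group $K_\cY$ is compact, and $\cY$ consists of all $K_\cY$-invariant sets of $\cB(H_\cY)$.

\textup{(b)} Every isomorphism of $\cY$ onto a factor $\cY'$ of $T_{U'}$ is the restriction of $\Gamma(A)$ for an orthogonal map $A$ of $H_\cY$ onto $H_{\cY'}$. Moreover,
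$$AK_\cY A^{-1}=K_{\cY'},\qquad AUA^{-1}\in U'K_{\cY'}.$$
\end{theorem}

The idea is to show that the relatively independent joining over a factor is a mixture of Gaussian couplings. The possible obstructions have their spectrum in a small set of translations. We show that on such a joining they can only be eigenfunctions, and we condition on these.

Write $\T=\mathbb R/\mathbb Z$ and $e(\theta)=e^{2\pi\ii\theta}$. For a non-zero continuous symmetric measure $\sigma$ on $\T$ put
$$D=D(\sigma)=\{s\in\T:\ \sigma*\delta_s\not\perp\sigma\}.$$
This is a symmetric Borel set containing $0$. Call $\sigma$ \emph{admissible} if $\sigma(D+x)=0$ for every $x\in\T$. An admissible measure is singular, since otherwise $D$ contains a neighbourhood of $0$.

In any system, ergodic or not, $\Pi$ denotes the spectral projection of the Koopman operator corresponding to $D$. The $\sigma$-algebra generated by the eigenfunctions is denoted by $\cE$. Thus $L^2(\cE)$ is their closed span.

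\begin{theorem}\label{key}
Let $\sigma$ be admissible. Let $X^1,\dots,X^r$ be stationary real processes on one system. Suppose that each of them separately is centered Gaussian, with spectral measure $\sigma_k\ll\sigma$. Put $\xi=X^1_0+\dots+X^r_0$ and $V=\Pi(\xi^2)$. Then $0\le V\le r\sum_k\|\sigma_k\|$ and
$$\E\bigl(e^{\ii\xi+V/2}\mid\cE\bigr)=1.$$
\end{theorem}

The proof occupies Section 4. To apply the theorem we need two lemmas. The first belongs to the circle of ideas of Host, M\'ela and Parreau \cite{HMP}.

\begin{lemma}\label{transl}
Let $\sigma$ be singular, and let $\rho$ be a finite measure with $\rho(D+x)>0$ for some $x$. Then there are a set $\Lambda$ with $\rho(\Lambda)>0$ and integers $n_j\to\infty$ such that $e(n_js)\to1$ in $L^2(\rho|_\Lambda)$.
\end{lemma}

\begin{proof}
Let $k(s,\cdot)$ be the density with respect to $\sigma$ of the absolutely continuous part of $\sigma*\delta_{-s}$. For $s\in D$ it is positive on a set of positive $\sigma$-measure. By the differentiation theorem, for $\sigma$-almost every $\theta$ the variation of $\sigma*\delta_{-s}-k(s,\theta)\sigma$ on a dyadic arc $I$ shrinking to $\theta$ is $o(\sigma(I))$. The theorems of Fubini and Egorov give a point $\theta$ and a set $\Lambda_0$ with $\rho(\Lambda_0+x)>0$, on which this estimate is uniform and $k(s,\theta)$ is bounded away from zero. Put $\Lambda=\Lambda_0+x$.

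Given $\eps>0$, take $I$ small and put $\nu=\sigma|_I/\sigma(I)$. For $s\in\Lambda_0$ the measure $\nu*\delta_s$ is within $\eps$ in variation of $\sigma|_{I+s}/(k(s,\theta)\sigma(I))$. The latter measures form a precompact set, because $s\mapsto1_{I+s}$ is continuous in $L^1(\sigma)$. Hence there is a Borel map $\pi:\Lambda\to\Lambda$ with finitely many values such that $\|\nu*\delta_s-\nu*\delta_{\pi s}\|\le3\eps$.

Let $\varphi_N$ be the Fej\'er kernel and $f_N=(\nu*\varphi_N)^{1/2}$. Then $\|f_N\|_2=1$, and $f_N\to0$ weakly because $\nu$ is singular. The inequality $|\sqrt a-\sqrt b|^2\le|a-b|$ and Parseval's identity give
$$\sum_n|\widehat f_N(n)|^2\int_\Lambda|e(ns)-e(n\pi s)|^2\,d\rho(s)\le3\eps\rho(\Lambda).$$
So the integral is at most $4\eps\rho(\Lambda)$ for infinitely many $n$. Among these we find $n,n'$ arbitrarily far apart with $|e(n\pi s)-e(n'\pi s)|^2\le\eps$ for all $s$. Then the norm of $e((n-n')s)-1$ in $L^2(\rho|_\Lambda)$ is at most $5\sqrt{\eps\rho(\Lambda)}$. The set $\Lambda$ does not depend on $\eps$, and the lemma follows.
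\end{proof}

If $\rho$ is the spectral measure of a function, its spectral projection onto $\Lambda$ is a non-zero rigid function. Consequently, for singular $\sigma$:
\begin{itemize}
\item in a mildly mixing system, $\Pi f=\E f$ for all $f$;
\item if $\sigma$ is a finite sum of spectral measures of centered functions in mildly mixing systems, then $\sigma$ is admissible.
\end{itemize}

\begin{lemma}\label{rigid}
Let two mildly mixing systems on $\Omega$ and $\Omega'$ have a common factor $Y$. Then every rigid function on the relatively independent joining $\Omega\times_Y\Omega'$ is $\cE$-measurable.
\end{lemma}

\begin{proof}
We adapt the proof of the Peter--Weyl theorem. Fix $n_j\to\infty$. Let $\cA$ and $\mathcal M$ be the closed spaces of $L^2$ functions rigid along $(n_j)$ on $\Omega\times_Y\Omega$ and $\Omega\times_Y\Omega'$, respectively. Regard such a function $v$ as a field of Hilbert--Schmidt kernels $v_y$ on the fibres over $y\in Y$. Juxtaposition will mean composition of kernels.

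Let $v,w$ both lie in $\cA$ or both in $\mathcal M$. The conditional expectation of the pointwise product of $v$ and $\bar w$, given either coordinate, is rigid in $L^1$. By mild mixing it equals the constant $\langle v,w\rangle$. In particular $\|v_y\|_{HS}=\|v\|$ almost everywhere. Composition is therefore jointly continuous, and it preserves rigidity. So $\cA\mathcal M\subset\mathcal M$, $\mathcal M\mathcal M^*\subset\cA$, and $\cA$ is a proper $H^*$-algebra. By Ambrose's theorem \cite{A}, $\cA$ is the orthogonal sum of its minimal closed ideals $J_\alpha$, each isomorphic to a full algebra of Hilbert--Schmidt operators.

Let $p\in\cA$ be a self-adjoint idempotent. Then $p_y$ is a projection of rank $\|p\|^2$. If $v_1,\dots,v_m$ are orthonormal in $p\mathcal M$, then for almost every $\omega'$ the functions $v_l(\cdot,\omega')$ are orthonormal on the fibre and lie in the range of $p_y$. Hence $\dim p\mathcal M\le\|p\|^2$. In the same way $\dim p\cA\le\|p\|^2$.

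Thus every $J_\alpha$ is finite-dimensional and has a unit $p_\alpha$. The dynamics permutes the mutually orthogonal elements $p_\alpha$. As they are rigid, each is periodic. So each $p_\alpha\mathcal M$ is a finite-dimensional space invariant under a power of the dynamics, and it lies in $L^2(\cE)$. These spaces span $\mathcal M$. Indeed, if $v$ is orthogonal to all of them, then $p_\alpha v=0$ for all $\alpha$, whence $vv^*=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\iota:L^2(\cY)\to L^2(\cY')$ be an isomorphism of factors. Form the relatively independent joining over it, with Markov operator $\Phi=\iota\,\E(\cdot\mid\cY)$. The sum $\sigma$ of the spectral types of $U$ and $U'$ is admissible. By Lemmas \ref{transl} and \ref{rigid}, a continuous spectral measure in this joining vanishes on $D$. So the range of $\Pi$ lies in $L^2(\cE)$.

For $\xi=X(h)+X'(g)$, Theorem \ref{key} now gives $\E(e^{\ii t\xi}\mid\cE)=e^{-t^2V/2}$ for all real $t$. Hence $X$ and $X'$ are jointly Gaussian conditionally on $\cE$. By weak mixing, each of them is independent of $\cE$. Their conditional law is therefore the Gaussian coupling of a random contraction $Q:H\to H'$, and
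$$\Phi=\E\,\Gamma(Q).$$
For $f\in L^2(\cY)$ we have $\|\Phi f\|=\|f\|\ge\|\Gamma(Q)f\|$. Strict convexity and separability show that, almost surely, $\Gamma(Q)=\iota$ on $L^2(\cY)$.

Fix such a $Q$ and $f\in L^2(\cY)$. Since $\|Q^{\odot n}f_n\|=\|f_n\|$, we have $\|QM_n\|_{HS}=\|M_n\|_{HS}$. Thus $Q^*Q$ is the identity on the range of $M_n$, and hence on $H_\cY$. If $M_n'$ is the operator corresponding to $(\iota f)_n$, then
\begin{equation}\label{conj}
M_n'M_n'^*=QM_nM_n^*Q^*.
\end{equation}
So $A=Q|_{H_\cY}$ is an orthogonal map onto $H_{\cY'}$, and $\Gamma(A)$ extends $\iota$. Clearly $AK_\cY A^{-1}=K_{\cY'}$. The operators $\Gamma(AUA^{-1})$ and $\Gamma(U')$ agree on $L^2(\cY')$. This proves (b).

For (a), let $\iota$ be the identity. Then $Q|_{H_\cY}\in K_\cY$ almost surely. If $f\in L^2(\cB(H_\cY))$ is $K_\cY$-invariant, then $\E(f\mid\cY)=\E\,\Gamma(Q)f=f$, so $f$ is $\cY$-measurable. As in \eqref{conj}, every $k\in K_\cY$ commutes with the compact operators $M_nM_n^*$. Their eigenspaces with non-zero eigenvalues are finite-dimensional and span $H_\cY$. Hence $K_\cY$ is compact.
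\end{proof}

In particular, every non-trivial factor contains a quadratic form $q_L=\sum_aX(e_a)^2$, where $(e_a)$ is an orthonormal basis of a non-zero finite-dimensional $K_\cY$-invariant subspace $L$. This gives a dynamical form of Cram\'er's decomposition theorem.

\begin{corollary}
If a deterministic mildly mixing $T_U$ is the direct product of two factors, then these are $\cB(L)$ and $\cB(L^\perp)$ for an invariant subspace $L$.
\end{corollary}

\begin{proof}
We have $\Cov(q_L,q_{L'})=2\|P_LP_{L'}\|_{HS}^2$, where $P_L$ is the projection onto $L$. So independent factors have orthogonal spaces $H_{\cY_1}$ and $H_{\cY_2}$. If the factors generate, these spaces span $H$, and $K_{\cY_1}\times K_{\cY_2}$ fixes every set. Both groups are then trivial.
\end{proof}

\medskip\noindent\textbf{Weak mixing is not enough.}
Let $R$ be the infinite rank one transformation of a space $(Z,m)$ with tower heights $h_j=3^{j^2}$, built as follows. Tower $j$ is cut into two columns, one is stacked on the other, and all spacers go on top. The operator $U_1f=f\circ R^{-1}$ satisfies $U_1^{h_j}\to\frac12I$ weakly, so its spectrum is continuous and singular.

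Let $\lambda$ be the law of $\sum_j\pm3^{-j^2}$ with independent fair signs. It is continuous and singular. Let $U_2$ be multiplication by $e(\theta)$ on the closed real span of the characters in $L^2(\lambda)$. Write $X$ and $Y$ for the Gaussian families of $T_{U_1}$ and $T_{U_2}$, and $y$ for a point of the second system.

Let $\ell_j(z)$ be the level of $z$ in tower $j$, defined for large $j$. Then $\ell_{j+1}-\ell_j\in\{0,h_j\}$, and $|e(h_j\theta)-1|\le C9^{-j}$ on the support of $\lambda$. So the unit vectors $\psi_z=\lim_je(\ell_j(z)\theta)$ exist, and $\psi_{Rz}=U_2\psi_z$. Put
$$u_y(z)=\operatorname{sign}Y(\psi_z)(y),\qquad X'(f)=X(u_yf).$$
The family $X'$ is Gaussian and independent of $y$. Since $u_{T_{U_2}y}=u_y\circ R$, we have $X'(f)\circ T_{U_1\oplus U_2}=X'(U_1f)$. So $X'$ generates a factor of the deterministic weakly mixing automorphism $T_{U_1\oplus U_2}$.

This factor contains no form $q_L$. Suppose that it contains
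$$\sum_a\bigl(X(f_a)+Y(g_a)\bigr)^2=\sum_a\bigl(X'(u_yf_a)+Y(g_a)\bigr)^2 .$$
As a polynomial in $X'$, this cannot depend on $y$. Hence some $f_a$ is non-zero, and the kernel $u_y(z)u_y(z')\sum_af_a(z)f_a(z')$ does not depend on $y$. It follows that $\psi_z=\pm\psi_{z'}$ for a set of pairs of positive measure. By recurrence, $U_2^n\psi_z=\pm\psi_z$ for some $z$ and some $n\ne0$. This contradicts the continuity of $\lambda$.

\section{Self-joinings, quasi-similarity and hereditarily stable properties}

A joining of Gaussian automorphisms is \emph{Gaussian} if all finite sums $\sum_kX^k(h_k)$ are Gaussian variables.

\begin{theorem}\label{gag}
Let $\sigma$ be the spectral type of $U$.

\textup{(a)} All ergodic self-joinings of $T_U$ are Gaussian if and only if $\sigma*\delta_s\perp\sigma$ for every $s\ne0$.

\textup{(b)} Let $T_U$ be deterministic and mildly mixing. Then every pairwise independent self-joining of $T_U$, of any order, is the product measure. Every mildly mixing self-joining is Gaussian.
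\end{theorem}

\begin{proof}
By Theorem \ref{key}, if $\sigma$ is admissible, a joining is Gaussian as soon as $\Pi(\xi^2)$ is constant for all $\xi=\sum_kX^k(h_k)$.

If $D=\{0\}$, then $\sigma$ is admissible and $\Pi=\E$ in every ergodic system. This proves sufficiency in (a). Also $\Pi=\E$ in a mildly mixing joining. In a pairwise independent joining, the functions $X^k(h_k)X^l(h_l)-\E X^k(h_k)X^l(h_l)$ have spectral measures absolutely continuous with respect to $\sigma*\sigma$, for $k=l$ as well as for $k\ne l$. Since $(\sigma*\sigma)(D)=0$, the joining is Gaussian. Its components are uncorrelated, so it is the product. This proves (b).

Necessity in (a) is a standard construction; compare \cite{LPT}. Let $0\ne s\in D$. Choose $\nu\neq0$ with $\nu\le\sigma$ and $\nu*\delta_s\le\sigma$, on an arc so small that both measures are singular to their reflections. The complexified Gaussian space contains circular processes $\zeta$ and $\zeta'$ with spectral measures $\nu$ and $\nu*\delta_s$. Let $\vartheta$ be an independent uniform point of the closed group generated by $s$, moving by rotation. The process $e(\vartheta+ns)\zeta_n$ has the law of $\zeta'$. Complete it, by an independent Gaussian family, to a second copy of $T_U$. The resulting self-joining is ergodic and has the eigenvalue $e(s)$. A Gaussian self-joining would be weakly mixing.
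\end{proof}

The next theorem allows a non-Gaussian partner.

\begin{theorem}\label{image}
Let $U$ have admissible spectral type, and let $\Phi$ be a Markov operator intertwining $T_U$ with a mildly mixing automorphism $S$. Then $\Phi X(h)$ is a Gaussian variable for every $h\in H$.
\end{theorem}

\begin{proof}
Let $X^1,X^2,\dots$ be copies of $X$, each joined to $S$ by $\Phi$, and conditionally independent given $S$. The averages $\xi_n=\frac1n\sum_{k\le n}X^k(h)$ converge in $L^4$ to $f=\Phi X(h)$. By Theorem \ref{key}, $V_n=\Pi(\xi_n^2)$ lies in $[0,\|h\|^2]$ and $\E e^{\ii t\xi_n+t^2V_n/2}=1$. Moreover $V_n\to\Pi(f^2)=\E f^2$ in $L^2$, because $S$ is mildly mixing. Hence $\E e^{\ii tf}=e^{-t^2\E f^2/2}$.
\end{proof}

\begin{corollary}
Let $T_U$ be deterministic and mildly mixing. Then $T_U$ is a factor of every automorphism $S$ quasi-similar to it.
\end{corollary}

\begin{proof}
Quasi-similar systems are spectrally isomorphic \cite{FL}, so $S$ is mildly mixing. Let $\Phi$ be an injective Markov intertwiner from $T_U$ to $S$. The closure of $\Phi X(H)$ is an invariant Gaussian space. By polar decomposition, the Koopman operator on it is orthogonally equivalent to $U$.
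\end{proof}

By \cite{RT}, the corresponding statement for absolutely continuous spectrum is false: a Bernoulli shift of infinite entropy is quasi-similar to one of finite entropy.

\begin{corollary}
Let $(\eta_n)$ be a centered mildly mixing real stationary process with singular spectral measure $\sigma$. Suppose that for some $c>0$ every finite sum $\zeta=\sum b_n\eta_n$ satisfies
$$\mathbf P\bigl(|\zeta|>x\|\zeta\|_2\bigr)\le2e^{-cx^2}\qquad(x>0).$$
Then the process is Gaussian.
\end{corollary}

\begin{proof}
Van Handel \cite[Corollary 1.2]{vH} proved the following. If all unit linear functionals of a centered random vector $Z$ have tails at most $2e^{-x^2/2}$, then $Z$ can be coupled with a standard Gaussian vector $G$ so that $Z=c_0\E(G\mid Z)$, with $c_0$ universal.

Apply this to $(\eta_0,\dots,\eta_{N-1})$, in coordinates where its covariance is a suitable multiple of the identity. We obtain a coupling of $\eta$ with a Gaussian process $X$ of spectral measure $C\sigma$, where $C$ does not depend on $N$, such that $\E(X_n\mid\eta)=\eta_n$ for $0\le n<N$. Average it over the first $N$ shifts and take a weak limit. This gives a joining with $\E(X_n\mid\eta)=\eta_n$ for all $n$. The measure $\sigma$ is admissible, so Theorem \ref{image} applies.
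\end{proof}

A property is \emph{hereditarily stable} if it passes to factors and to systems generated by factors that have it. For a sequence $P=(P_j)$ of finite sets of integers, the Kirillov--Kushnirenko entropy is
$$h_P(T)=\sup_\alpha\limsup_j\frac1{|P_j|}H\Bigl(\bigvee_{p\in P_j}T^p\alpha\Bigr),$$
where $\alpha$ ranges over finite partitions. Ryzhikov and Thouvenot \cite{RT} asked whether combinations of these entropy invariants account for all hereditarily stable properties. They do not, even among mixing systems.

\begin{corollary}
There are two mixing automorphisms with equal $P$-entropy for every $P$, and a hereditarily stable property that holds for exactly one of them.
\end{corollary}

\begin{proof}
Let $T_U$ be mixing with simple spectrum \cite{N}. It is GAG \cite{LPT}, so $D(\sigma)=\{0\}$. We have $T_{-U}=JT_U$, where $J=T_{-I}$ is an involution commuting with $T_U$. The two automorphisms move each partition $\alpha\vee J\alpha$ in the same way. So all their $P$-entropies agree.

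Being a factor of a countable self-joining of $T_U$ is a hereditarily stable property. If $T_{-U}$ had it, it would be a factor of an ergodic self-joining. That joining is a Gaussian automorphism $T_{U'}$ with $U'$ of type $\sigma$, by the proof of Theorem \ref{gag}(a). By Theorem \ref{main}(b), $-U$ would be equivalent to a part of $U'$. Then $\sigma*\delta_{1/2}\ll\sigma$, a contradiction.
\end{proof}

We leave open the following question: \emph{are pairwise independent self-joinings products for every ergodic deterministic Gaussian automorphism?}

\section{Proof of the exponential identity}

We now prove Theorem \ref{key}. The frequencies will be cut into blocks, and in a limit system the parts of $\xi$ in these blocks will be martingale differences. Each block will either be small or be exactly Gaussian given the past. The sum of the conditional variances will approximate $\Pi(\xi^2)$.

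Call a function $\phi$ \emph{thin} if $\Pi\phi=\phi$. Admissibility gives $(\rho*\sigma)(D)=0$ for every finite measure $\rho$. Hence, if a stationary Gaussian family $Y$ of spectral type $\ll\sigma$ is independent of an invariant $\sigma$-algebra $\cF$, then
\begin{equation}\label{null}
\Pi\phi=\Pi\,\E(\phi\mid\cF)\qquad\text{for all }\phi\in L^2(\cF\vee\cB(Y)).
\end{equation}
Here $\cB(Y)$ is the $\sigma$-algebra generated by $Y$. In particular, the thin functions in this space are $\cF$-measurable.

Put $\tau=r\sum_k\sigma_k$; we may assume $\tau\neq0$. Let $H_\tau$ be the closed real span of the characters in $L^2(\tau)$, with an orthonormal basis $(e_a)$. Call a real stationary process $\eta$ \emph{dominated} if $e(n\theta)\mapsto\eta_n$ extends to a linear map $h\mapsto\eta(h)$ on $H_\tau$ with
$$\E e^{\eta(h)}\le e^{\|h\|^2/2}.$$
This map is continuous into every $L^p$, $p<\infty$. By H\"older's inequality, a jointly stationary sum of $r$ centered Gaussian processes with spectral measures at most $\sigma_1,\dots,\sigma_r$ is dominated.

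\medskip\noindent\textbf{Conditional covariances.}

\begin{lemma}\label{thin}
Let $\eta$ be dominated, let $\cG$ be an invariant $\sigma$-algebra, and suppose that
\begin{equation}\label{square}
\sum_a\E\,\Cov(\eta_0,\eta(e_a)\mid\cG)^2<\infty .
\end{equation}
Then $\Cov(\eta(h),\eta(g)\mid\cG)$ is thin for all $h,g\in H_\tau$.
\end{lemma}

\begin{proof}
By continuity it suffices to treat $c(m,n)=\Cov(\eta_m,\eta_n\mid\cG)$. By \eqref{square} there is $v\in L^2(\mathbf P\times\tau)$ with $c(0,n)=\int e(n\theta)v(\cdot,\theta)\,d\tau(\theta)$.

Let $\phi$ have spectral measure $\rho$ with $\rho(D)=0$. Identify its cyclic space with $L^2(\rho)$. Projecting $v(\cdot,\theta)$ onto this space gives $u\in L^2(\rho\times\tau)$. Since $c(m,n)=c(0,n-m)\circ T^m$,
$$\langle c(m,n),\phi\rangle=\iint e\bigl(ms+(n-m)\theta\bigr)\,u(s,\theta)\,d\rho(s)\,d\tau(\theta).$$
The left side is symmetric in $m,n$. So the measure $u\cdot(\rho\times\tau)$ is invariant under $(s,\theta)\mapsto(s,s-\theta)$. For $\rho$-almost every $s$, the measure $u(s,\cdot)\tau$ is therefore absolutely continuous with respect to both $\tau$ and $\tau*\delta_s$. As $s\notin D$, it vanishes. Thus $c(m,n)\perp\phi$.
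\end{proof}

\noindent\textbf{Observation through noise.}
Let $\eta$ be dominated and $\cF$ an invariant $\sigma$-algebra. Multiply the system by an independent centered Gaussian family $W_t(h)$, $t\ge0$, $h\in H_\tau$, with
$$\E W_s(h)W_t(g)=\min(s,t)\langle h,g\rangle,\qquad W_t(h)\circ T=W_t(e(\theta)h).$$
Put $O_t=t\eta+W_t$ and $\cG_t=\cF\vee\cB(O_s:s\le t)$. We call $\cG=\bigcap_{t>0}\cG_t$ the \emph{germ} of the observation of $\eta$ over $\cF$.

The bridge $O_s-\frac stO_t=W_s-\frac stW_t$, $s\le t$, is independent of $W_t$ and of the original system. So for functions on the original system, conditioning on $\cG_t$ is the same as conditioning on $\cF\vee\cB(O_t)$.

\begin{lemma}\label{noise}
Conditionally on the germ $\cG$, the process $\eta$ is Gaussian.
\end{lemma}

\begin{proof}
Put $z_a=\eta(e_a)$. Let $\cG_t^p$ be generated by $\cF$ and $O_s(e_a)$, $s\le t$, $a\le p$. The filtering equation \cite{FKK} for this finite-dimensional observation is
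$$d\,\E(\eta_0\mid\cG_t^p)=\sum_{a\le p}\Cov(\eta_0,z_a\mid\cG_t^p)\,dB_t^a,$$
where the innovations $B^a$ are independent Brownian motions. Apply It\^o's isometry and let $p\to\infty$. Martingale convergence and Fatou's lemma give
$$\int_0^\infty\sum_a\E\,\Cov(\eta_0,z_a\mid\cG_t)^2\,dt\le\E\eta_0^2 .$$
So \eqref{square} holds for $\cG_t$ for almost every $t$. Fix such a $t$.

Let $y$ be the coordinate of the factor $\cF$, and $o=(O_t(e_a))_a$. Let $\nu_{y,o}$ be the conditional law of $z=(z_a)$, and $c_{ab}(y,o)$ its covariances. By Lemma \ref{thin} these are thin. By \eqref{null}, the function $c_{ab}(y,tz+W_t)$ does not depend on $W_t$. The law of $W_t$ is quasi-invariant under shifts by finitely supported vectors $g$. Hence
$$c_{ab}(y,o+g)=c_{ab}(y,o)\quad\text{almost surely}.$$

On the other hand, the law of $(y,z,o-g)$ has density
$$\exp\langle g,z\rangle\cdot\exp\bigl(-\langle g,o\rangle/t-|g|^2/2t\bigr)$$
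with respect to the law of $(y,z,o)$. Thus $\nu_{y,o+g}$ is the normalization of $e^{\langle g,z\rangle}\nu_{y,o}$. Its covariance is the Hessian at $g$ of the logarithm of the Laplace transform of $\nu_{y,o}$. Almost surely, this transform is finite on each finite coordinate subspace, and its logarithm has the same Hessian at all rational $g$. The logarithm is therefore quadratic, and $\nu_{y,o}$ is Gaussian.

Now let $t\to0$ through such values. By reverse martingale convergence, the conditional means, variances and Laplace transforms converge to those given $\cG$.
\end{proof}

\noindent\textbf{An information estimate.}
Write $\|\theta\|$ for the distance from $\theta$ to $0$. The $N$ \emph{cells} of order $N$ are the symmetric sets obtained by dividing the range $[0,1/2]$ of $\|\theta\|$ into $N$ equal intervals. Each has Lebesgue measure $1/N$. Let $\kappa_N$ be the probability density on $\T$ proportional to $(1+N^2\|\theta\|^2)^{-1}$.

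For $p(\theta)=\sum_{n=0}^{N-1}b_ne(n\theta)$ with real $b_n$, and every cell $I$,
\begin{equation}\label{harnack}
\sup_I|p|^2\le C\inf_I\,\bigl(|p|^2*\kappa_N\bigr)
\end{equation}
with an absolute constant $C$. Indeed, $|p|^2$ is even and equals its convolution with the de la Vall\'ee Poussin kernel $2\varphi_{2N}-\varphi_N$. The modulus of that kernel is at most $C\kappa_N$, and $\kappa_N$ changes by a bounded factor over distances at most $1/N$.

\begin{lemma}\label{info}
Let $Y,\zeta^1,\dots,\zeta^p$ be jointly stationary real processes. Suppose that $Y$ is centered Gaussian and that its spectral measure gives mass at most $a$ to each cell of order $N$. Suppose that the spectral measure of $\zeta^l$ is carried by $d_l$ cells and is at most a non-zero symmetric measure $\tau_l$. Put
$$Z^l=\sqrt{t_l}\,\zeta^l+N^l,$$
where the $N^l$ are stationary centered Gaussian processes with spectral measures $\tau_l*\kappa_N$, independent of each other and of the rest. Let $F$ be bounded and Lipschitz, let $|G|\le1$, and let both depend only on times in $[0,N/2]$. Then
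$$|\Cov(F(Y),G(Z))|\le C_F\Bigl(a\sum_lt_ld_l\Bigr)^{1/2},$$
where $C_F$ depends only on the Lipschitz constant of $F$ and the number of its arguments.
\end{lemma}

\begin{proof}
Restrict all processes to the times $0,\dots,N-1$. By \eqref{harnack},
$$\E\Bigl(\sum b_nY_n\Bigr)^2\le a\sum_I\sup_I|p|^2\le CaN\sum b_n^2 .$$
So the covariance matrix of $Y$ has norm at most $CaN$. Let $\Psi(Y,Z)$ be the average of the shifts of $(F(Y)-\E F(Y))\,G(Z)$ by $n$, $0\le n<N/2$. Its expectation is the covariance to be estimated. For a fixed value $z$, the function $\Psi(\cdot,z)$ has Lipschitz constant at most $C_FN^{-1/2}$. Gaussian concentration gives $\E e^{s\Psi(Y,z)}\le e^{C_Fas^2}$ for real $s$. The Donsker--Varadhan inequality, used as in \cite{XR}, then yields
$$|\E\Psi(Y,Z)|\le\bigl(4C_F\,a\,\mathrm I(Y;Z)\bigr)^{1/2},$$
where $\mathrm I$ is mutual information.

This information is at most the mean relative entropy of the law of $Z$ given $(Y,\zeta)$ with respect to the law of the noise. That is,
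$$\mathrm I(Y;Z)\le\tfrac12\sum_lt_l\tr(\Sigma_l\Delta_l^{-1}),$$
where $\Sigma_l$ and $\Delta_l$ are the second moment matrices of $\zeta^l$ and $N^l$. For $\theta$ in a cell $I$, \eqref{harnack} gives
$$b^{\mathsf T}\Delta_lb=\int(|p|^2*\kappa_N)\,d\tau_l\ge C^{-1}\tau_l(I)\,|p(\theta)|^2 .$$
Hence $x^{\mathsf T}\Delta_l^{-1}x\le C/\tau_l(I)$ for each of the vectors $x=(\cos2\pi n\theta)_n$ and $x=(\sin2\pi n\theta)_n$. The matrix $\Sigma_l$ is the integral of the sum of the two matrices $xx^{\mathsf T}$ against the spectral measure of $\zeta^l$. Therefore $\tr(\Sigma_l\Delta_l^{-1})\le2Cd_l$.
\end{proof}

\noindent\textbf{The blocks.}
Order the cells of order $N$ by decreasing $\tau$-mass. For $0<u\le1$, let $q_N(u)$ be the least $q$ such that the first $q$ cells have mass at least $u\|\tau\|$. Since $\tau$ is continuous, the largest mass of a cell tends to $0$, and $q_N(u)\to\infty$.

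Fix $\eps=1/M$ with $M\ge4$ an integer. Divide $[0,1]$ into $M$ stretches of length $\eps$, and each stretch into $M$ steps of length $\eps^2$. Pass to a subsequence of $N$ along which $q_N(v)/q_N(u)$ has a limit in $[1,\infty]$ for every step $[u,v]$ with $u>0$. Call the step \emph{wide} if the limit is infinite. Delete the step $[0,\eps^2]$, and delete the first and last wide steps in each stretch that has any. The deleted length is at most $3\eps$.

Let $[u_j,v_j]$, $j=1,\dots,m$, be the remaining maximal intervals, in increasing order. Consecutive ones are separated by a wide step. Call $j$ \emph{regular} if $[u_j,v_j]$ contains no wide step. Otherwise the interval lies inside one stretch, and we call $j$ \emph{small}.

Let $B_j$ be the union of the cells with indices in $(q_N(u_j),q_N(v_j)]$. It has $d_j\le q_N(v_j)$ cells, each of mass at most $a_j=\|\tau\|/q_N(u_j)$. As $N\to\infty$,
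\begin{equation}\label{levels}
a_j\to0,\qquad a_jd_l\to0\quad(l<j),\qquad a_jd_j=O(1)\quad(j\text{ regular}).
\end{equation}
Also $\tau(B_j)\to\beta_j=(v_j-u_j)\|\tau\|$. For small $j$ we have $\beta_j\le\eps\|\tau\|$.

\medskip\noindent\textbf{The limit system.}
Let $X^{k,j}$ be the spectral projection of the process $X^k$ onto $B_j$. Choose countably many bounded eigenfunctions generating $\cE$. Their real and imaginary parts are stationary processes, each with spectral measure carried by one cell. Along a further subsequence, the joint laws of these processes, the $X^k$ and the $X^{k,j}$ converge weakly.

We keep the same notation in the limit system, where $\cE$ still means the $\sigma$-algebra generated by the chosen eigenfunctions. The joint law of $\cE$ and the $X^k$ is unchanged, and so is $V$. Each $X^{k,j}$ is Gaussian with a spectral measure $\sigma_{k,j}\le\sigma_k$, and $r\sum_k\|\sigma_{k,j}\|=\beta_j$. Each $X^k_0-\sum_jX^{k,j}_0$ is Gaussian with variance $O(\eps)$. Put
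$$\eta^j=\sum_kX^{k,j},\qquad\xi_j=\eta^j_0 .$$
Then $\eta^j$ is dominated and
\begin{equation}\label{approx}
\Bigl\|\xi-\sum_j\xi_j\Bigr\|_4=O(\sqrt\eps).
\end{equation}
Constants in estimates involving $\eps$ or $\beta_j$ depend only on $r$ and $\|\tau\|$.

Adjoin independent copies $W^1,\dots,W^m$ of the noise $W$. Let $\cF_j$ be generated by $\cE$ and $\eta^l,W^l$, $l\le j$. For small $j$ put $\cG_j=\cF_{j-1}$. For regular $j$ let $\cG_j$ be the germ of the observation $O^j_t=t\eta^j+W^j_t$ over $\cF_{j-1}$. In both cases $\cG_j$ is invariant and $\cF_{j-1}\subset\cG_j\subset\cF_j$.

\emph{We claim that each process $X^{k,j}$ is independent of $\cG_j$.}

Before passing to the limit, apply Lemma \ref{info} with $Y=X^{k,j}$. Observe finitely many of the eigenfunction processes and the $\eta^l$, $l<j$, all with a parameter $t'$. For regular $j$, also observe $\eta^j$ with a parameter $t$. Take $\tau_l=\tau$ for the $\eta^l$, and their own spectral measures for the eigenfunction processes. Let $F$ be a bounded Lipschitz cylinder function, and let $G$ be a continuous cylinder function with $|G|\le1$.

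By \eqref{levels}, the limit superior of the bound in the lemma is at most $C\sqrt t$, where $C$ does not depend on $t$, $t'$ or $G$. Since $\tau*\kappa_N\to\tau$ weakly, the observation of $\eta^j$ converges in law, jointly with the rest, to $O^j_t/\sqrt t$. Divide the other observations by $\sqrt{t'}$ and let $t'\to\infty$. Their noise disappears. Taking the supremum over $G$ gives
$$\bigl\|\E\bigl(F(X^{k,j})\mid\cE\vee\cB(\eta^1,\dots,\eta^{j-1},O_t^j)\bigr)-\E F(X^{k,j})\bigr\|_1\le C\sqrt t .$$
Adding the independent noises $W^l$, $l<j$, and the bridge of $W^j$ does not change the conditional expectation. Letting $t\to0$ proves the claim for regular $j$. For small $j$ we omit $O^j_t$, and the bound is $0$ at once.

\medskip\noindent\textbf{Summation.}
Put $V_j=\E(\xi_j^2\mid\cG_j)$. The claim gives
$$\E(\xi_j\mid\cG_j)=0,\qquad V_j\le\beta_j,\qquad\E(\xi_j^4\mid\cG_j)=O(\beta_j^2),$$
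and $\E(\eta^j(h)^2\mid\cG_j)\le\|h\|^2$ for $h\in H_\tau$. The last inequality implies \eqref{square}, so $V_j$ is thin by Lemma \ref{thin}.

For regular $j$, Lemma \ref{noise} gives $\E(e^{\ii\xi_j+V_j/2}\mid\cG_j)=1$. For small $j$, Taylor's formula shows that this conditional expectation is $1+O(\beta_j^{3/2})$. Since $\sum V_j\le\|\tau\|$, successive conditioning yields
\begin{equation}\label{mart}
\E\Bigl(\exp\Bigl(\ii\sum_j\xi_j+\frac12\sum_jV_j\Bigr)\Bigm|\cE\Bigr)=1+O(\sqrt\eps).
\end{equation}

It remains to identify $\sum V_j$. For $l<j$, the claim and \eqref{null} give $\Pi(\xi_lX_0^{k,j})=0$. Hence $\Pi(\xi_l\xi_j)=0$.

Let $j$ be regular. Conditionally on $\cG_j$, the process $\eta^j$ is centered Gaussian, and $h\mapsto\eta^j(h)$ is a contraction. The tensor square of a contraction is a contraction. So for a real sequence $(b_n)$ with finite support,
$$\E\Bigl(\sum_nb_n\,(\xi_j^2-V_j)\circ T^n\Bigr)^2\le2\int\Bigl|\sum_nb_ne(n\theta)\Bigr|^2d(\tau*\tau).$$
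The spectral measure of $\xi_j^2-V_j$ is thus at most $2\,\tau*\tau$, which vanishes on $D$. Therefore $\Pi(\xi_j^2)=V_j$.

For small $j$, the functions $\xi_j^2-V_j$ are martingale differences. Their sum has squared $L^2$ norm $O(\sum_{j\text{ small}}\beta_j^2)=O(\eps)$. Together with \eqref{approx}, these facts give
$$\Bigl\|\Pi(\xi^2)-\sum_jV_j\Bigr\|_2=O(\sqrt\eps).$$
Since $\eps$ is arbitrary and the law of $V=\Pi(\xi^2)$ does not depend on it, $0\le V\le\|\tau\|$. Substituting this estimate and \eqref{approx} into \eqref{mart}, we obtain
$$\bigl\|\E(e^{\ii\xi+V/2}\mid\cE)-1\bigr\|_1=O(\sqrt\eps).$$
The left side is a quantity of the original system, so it is zero. Theorem \ref{key} is proved.\qed

\begin{thebibliography}{99}
\bibitem{A} W. Ambrose, Structure theorems for a special class of Banach algebras, Trans. Amer. Math. Soc. 57 (1945), 364--386.
\bibitem{E} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013), 532--569.
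\bibitem{FS} C. Foia\c s, \c S. Str\u atil\u a, Ensembles de Kronecker dans la th\'eorie ergodique, C. R. Acad. Sci. Paris 267 (1968), 166--168.
\bibitem{FL} K. Fr\c aczek, M. Lema\'nczyk, A note on quasi-similarity of Koopman operators, J. London Math. Soc. 82 (2010), 361--375.
\bibitem{FKK} M. Fujisaki, G. Kallianpur, H. Kunita, Stochastic differential equations for the non linear filtering problem, Osaka J. Math. 9 (1972), 19--40.
\bibitem{vH} R. van Handel, On the subgaussian comparison theorem, arXiv:2512.18588.
\bibitem{H} B. Host, Mixing of all orders and pairwise independent joinings of systems with singular spectrum, Israel J. Math. 76 (1991), 289--298.
\bibitem{HMP} B. Host, J.-F. M\'ela, F. Parreau, Non singular transformations and spectral analysis of measures, Bull. Soc. Math. France 119 (1991), 33--90.
\bibitem{ILRS} A. Iwanik, M. Lema\'nczyk, T. de la Rue, J. de Sam Lazaro, Quelques remarques sur les facteurs des syst\`emes dynamiques gaussiens, Studia Math. 125 (1997), 247--254.
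\bibitem{JR} A. del Junco, D. Rudolph, On ergodic actions whose self-joinings are graphs, Ergodic Theory Dynam. Systems 7 (1987), 531--557.
\bibitem{LPT} M. Lema\'nczyk, F. Parreau, J.-P. Thouvenot, Gaussian automorphisms whose ergodic self-joinings are Gaussian, Fund. Math. 164 (2000), 253--293.
\bibitem{N} D. Newton, On Gaussian processes with simple spectrum, Z. Wahrsch. Verw. Gebiete 5 (1966), 207--209.
\bibitem{NP} D. Newton, W. Parry, On a factor automorphism of a normal dynamical system, Ann. Math. Statist. 37 (1966), 1528--1533.
\bibitem{R} T. de la Rue, Entropie d'un syst\`eme dynamique gaussien: cas d'une action de $\mathbb Z^d$, C. R. Acad. Sci. Paris 317 (1993), 191--194.
\bibitem{RT} V. V. Ryzhikov, J.-P. Thouvenot, Quasi-similarity, entropy and disjointness of ergodic actions, Funktsional. Anal. i Prilozhen. 58:1 (2024), 117--124; arXiv:2303.09546.
\bibitem{Th} J.-P. Thouvenot, The metrical structure of some Gaussian processes, in: Ergodic Theory and Related Topics II (Georgenthal, 1986), Teubner, Leipzig, 1987, 195--198.
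\bibitem{V} A. M. Vershik, Polymorphisms, Markov processes, and quasi-similarity, Discrete Contin. Dyn. Syst. 13 (2005), 1305--1324.
\bibitem{XR} A. Xu, M. Raginsky, Information-theoretic analysis of generalization capability of learning algorithms, Advances in Neural Information Processing Systems 30 (2017).
\end{thebibliography}
\end{document}
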